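# The Martin boundary problem for the p-Laplacian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the p-Martin boundary of every bounded Lipschitz domain in $\mathbb R^n$ is its Euclidean boundary, for all $1<p<\infty$. For $p>n$ we prove the same in every bounded uniform domain, and we show that quotients of positive p-harmonic functions vanishing on the boundary are continuous up to the boundary. For $p$ near 1 we construct an NTA domain in which this continuity fails.

## 1. Introduction

Adamowicz and Lundström [AL] proved, for variable exponents, a boundary Harnack inequality in $C^{1,1}$ domains and a Carleson estimate in NTA domains. They name the Martin boundary as a main application of such estimates.

For $p=2$, such estimates imply that quotients of positive solutions vanishing on the boundary are continuous up to the boundary, and that the Martin boundary is the Euclidean boundary. See [HW], [JK] and [Ai] for Lipschitz, NTA and uniform domains. The proofs subtract one solution from another. For $p\neq2$ this step is unavailable, even for constant exponents. Its natural substitute, the strong comparison principle, is an open problem for $n\ge3$.

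A *kernel function* at $\xi\in\partial\Omega$ is a positive p-harmonic function in $\Omega$ that vanishes continuously on $\partial\Omega\setminus\{\xi\}$. The Martin boundary problem asks whether it is unique up to a constant factor. To my knowledge, the best previous results for $p\ne2$ and $n\geq3$ are these.

* Lewis and Nyström [LN1, LN2] proved the boundary Harnack inequality and Hölder continuity of quotients in Lipschitz domains. In [LN2] they proved uniqueness of kernel functions when the domain is convex, or $C^1$, or Lipschitz and sufficiently flat at $\xi$. See [LN3, LN4] for other classes of domains, including Reifenberg flat ones.
* Gkikas and Véron [GV] proved uniqueness among separable solutions in Lipschitz cones.
* Hara [Ha] proved the boundary Harnack inequality, that is, boundedness of quotients, in all uniform domains. He also showed that quotients need not have boundary limits for a wider class of weighted operators.

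Throughout, $n\ge2$ and $p$ is constant.

**Theorem A.** *Let $1<p<\infty$, let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, and fix $x_0\in\Omega$. For each $\xi\in\partial\Omega$ there is exactly one kernel function $K_\xi$ with $K_\xi(x_0)=1$. The map $\xi\mapsto K_\xi$ is a homeomorphism onto its image for locally uniform convergence. The p-Green functions normalized at $x_0$ converge to $K_\xi$ as their pole tends to $\xi$.*

**Theorem B.** *Let $p>n$ and let $\Omega\subsetneq\mathbb R^n$ be a uniform domain. Let $\xi\in\partial\Omega$ and $R<\operatorname{diam}\Omega$. If $u,v$ are positive and p-harmonic in $\Omega\cap B(\xi,R)$ and vanish continuously on $\partial\Omega\cap B(\xi,R)$, then*
$$\operatorname*{osc}_{\Omega\cap B(\xi,r)}\log\frac uv\le C\Big(\log\frac Rr\Big)^{-\alpha},\qquad 0<r\le R/C .$$
*Here $C,\alpha>0$ depend only on $n$, $p$ and the uniformity constant. If $\Omega$ is bounded, all conclusions of Theorem A hold.*

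**Theorem C.** *Let $k\ge3$, $n\ge2k+1$, $p>1$ and $p^2+12(p-1)<\big(\frac{2k}{k+2}\big)^2$. There are an unbounded NTA domain $\Omega\subset\mathbb R^n$ and two positive p-harmonic functions in $\Omega$, vanishing continuously on all of $\partial\Omega$, whose quotient has no limit at some boundary point.*

Theorem C covers $1<p\le1.03$ for $n\ge7$, and every $1<p<2\sqrt{13}-6\approx1.21$ for large $n$. Thus the Jerison–Kenig continuity theorem fails for the unweighted p-Laplacian, as does uniqueness of the kernel function at infinity. I do not settle general uniform domains for the remaining $p\le n$, nor whether the modulus in Theorem B is Hölder.

To prove Theorems A and B we show that, if $u/v$ keeps oscillating, each band of values just below its supremum must fill a definite fraction of space on average over many scales. There is not room for all these bands. This count, in the spirit of the Denjoy–Carleman–Ahlfors theorem, replaces the strong comparison principle.

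## 2. Notation and known facts

Write $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $\mathcal A(X)=|X|^{p-2}X$. We use
$$(\mathcal A(X)-\mathcal A(Y))\cdot(X-Y)\ge c(|X|+|Y|)^{p-2}|X-Y|^2,$$
$$|\mathcal A(X)-\mathcal A(Y)|\le C(|X|+|Y|)^{p-2}|X-Y|.\tag{2.1}$$

A domain is *uniform* if any two of its points $x,y$ are joined by a curve of length at most $C_\Omega|x-y|$ such that, for each $z$ on the curve, the shorter subarc ending at $z$ has length at most $C_\Omega d(z)$. An NTA domain is a uniform domain with the exterior corkscrew condition.

We use the comparison principle, the Harnack and weak Harnack inequalities [HKM], and the following facts.

**(F1)** A p-harmonic function is $C^{1,\alpha}_{\rm loc}$, and is smooth where its gradient is nonzero. If it is positive, then $|\nabla u|\le Cu/d$ and $[\nabla u]_{C^\alpha(B(x,d(x)/4))}\le Cu(x)d(x)^{-1-\alpha}$. Bounded solutions satisfy $C^{1,\alpha}$ estimates up to smooth boundaries with smooth data, also when the equation has a positive Lipschitz weight [Li].

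**(F2)** Where a positive solution vanishes continuously on the boundary, its zero extension is a $W^{1,p}_{\rm loc}$ subsolution and satisfies the Caccioppoli inequality. We also use the *growth lemma*: a nonnegative subsolution vanishing on a fixed fraction of $B_r$ satisfies $\sup_{B_r}u\le(1-c)\sup_{B_{2r}}u$ [HKM].

In (F3) and (F4), $\zeta\in\partial\Omega$, $K$ is a large structural constant, and $u,v$ are positive solutions in $\Omega\cap B(\zeta,Kr)$ vanishing continuously on $\partial\Omega\cap B(\zeta,Kr)$.

**(F3)** If $\Omega$ is uniform and $Kr<\operatorname{diam}\Omega$, the Carleson estimate and Harnack chains give $u(x)\ge c(d(x)/r)^\lambda\sup_{B(\zeta,2r)}u$ in $\Omega\cap B(\zeta,2r)$; see [AS] or [Ha, §§2–4].

**(F4)** If $\Omega$ is Lipschitz and $r$ is small, then in $\Omega\cap B(\zeta,r)$
$$\Big|\log\frac{u(x)}{v(x)}-\log\frac{u(y)}{v(y)}\Big|\le C\Big(\frac{|x-y|}r\Big)^\alpha,\qquad|\nabla v|\ge c\,\frac vd .$$
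See [LN2, Theorem 2 and Lemma 4.28].

**(F5)** If $p>n$, Hardy's inequality $\int|f/d|^p\le C\int|\nabla f|^p$ holds on $W^{1,p}_0(\Omega)$ for every open $\Omega\subsetneq\mathbb R^n$ [Le].

The next lemma is a form of a known second-derivative estimate (compare [Sa]).

**Lemma 1.** *Let $u$ be p-harmonic in an open set $O$, and let $s>p-1-\frac{p-1}{n-1}$. For Lipschitz $\phi$ with compact support in $O$, we have $|\nabla u|^{s/2}\phi\in W^{1,2}(\mathbb R^n)$ and*
$$\int\big|\nabla(|\nabla u|^{s/2}\phi)\big|^2\le C\int|\nabla u|^s|\nabla\phi|^2 .$$
*In particular $s=p$ is always allowed, and $s=p-2$ is allowed if $p>n$.*

*Proof.* On the set where $g=|\nabla u|>0$, put $\nu=\nabla u/g$ and $B=\mathrm{Id}+(p-2)\nu\otimes\nu$. Differentiating the equation gives
$$\operatorname{div}(g^{p-1}B\nabla g)=g^{p-2}\big(|D^2u|^2+(p-2)|\nabla g|^2\big).$$
At a given point take $e_1=\nu$. Then $g_i=u_{1i}$ and $\sum_{i>1}u_{ii}=-(p-1)u_{11}$. So the last bracket is at least
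$$(p-1)\Big(1+\frac{p-1}{n-1}\Big)u_{11}^2+p\sum_{i>1}u_{1i}^2\ \ge\ \Big(1+\frac{p-1}{n-1}\Big)B\nabla g\cdot\nabla g .$$
Hence $\operatorname{div}(g^{s-1}B\nabla g)\ge cg^{s-2}|\nabla g|^2$.

Multiply by $\phi^2\chi(g)$, where $\chi\geq0$ is nondecreasing and vanishes near $0$, and integrate. The term containing $\chi'$ has a favorable sign. Letting $\chi\uparrow1$ gives $\int_{\{g>0\}}g^{s-2}|\nabla g|^2\phi^2\le C\int g^s|\nabla\phi|^2$. This bounds the gradient of $(g^{s/2}-\tau)_+\phi$. Now let $\tau\downarrow0$. ∎

## 3. Proof of Theorems A and B

Take $\xi=0$ and put $w=u/v$. We treat two situations together.

* **(P)** $\Omega$ is bounded and $u,v$ are kernel functions at $0$. Either $p>n$ and $\Omega$ is uniform, or $p\le n$ and $\Omega$ is Lipschitz. We call the latter the *Lipschitz case*.
* **(Q)** $p>n$ and $u,v$ are as in Theorem B.

All radii are at most $r_*$, where $r_*$ is small depending on $\Omega$ in (P), and $r_*=R/C$ in (Q). Constants depend only on $n$, $p$ and the uniformity or Lipschitz constants.

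Let $x,y\in\Omega$ have norms in $[r/2,2r]$. Since $|z|\ge d(z)$, a uniform curve joining them stays in $\{r/C\le|z|\le Cr\}$. It has length at most $Cr$, and $d\ge c\min(d(x),d(y))$ along it. With $V(r)=\sup_{|x|=r}v$, (F3) and Harnack's inequality therefore give
$$c\,(d(x)/r)^\lambda V(r)\le v(x)\le CV(r),\qquad r/2\le|x|\le2r .\tag{3.1}$$
The analogous bounds hold for $u$.

### 3.1. Values of the quotient near the boundary

**Lemma 2.** *If $x\in\Omega$, $|x|=r$ and $0<\varepsilon<1$, there is $y\in\Omega$ with $r/2\le|y|\le2r$, $d(y)\ge c\varepsilon^Cr$ and $w(x)\le(1+\varepsilon)w(y)$. The same holds for $1/w$.*

*Proof.* In the Lipschitz case this follows from (F4). For $p>n$ we use a De Giorgi iteration over levels of the quotient; a related iteration appears in [Ha].

We may assume $d(x)\le cr$. Let $\zeta$ be a nearest boundary point. Rescale so that $x\in B(\zeta,1)$ and $B(\zeta,K)\subset\{r/2<|y|<2r\}$, with $r$ a fixed constant, and so that $\sup_{B(\zeta,2)}u=1$. For $s\le3/2$ put
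$$B_s=\Omega\cap B(\zeta,s),\qquad I(t,s)=\int_{B_s\cap\{w>t\}}(u/d)^p .$$
By (F2) and (F5), $I\le C$.

Suppose $w\le t$ on $B_s\cap\{d\ge\delta\}$, and put $\kappa=\delta^{1/(2p+2)}$ and $f=(u-tv)_+$. On $B_s\cap\{f>0\}$ we have $f\le\delta u/d$ and $|\nabla u|+t|\nabla v|\le Cu/d$. Let $\eta$ be a cutoff between $B_{s-\kappa}$ and $B_s$. Testing the difference of the equations for $u$ and $tv$ with $f\eta^p$, and using $p>2$, gives
$$\int|\nabla(f\eta)|^p\le C(\delta/\kappa)I(t,s).$$
Since $f\ge\kappa u/2$ where $w>(1+\kappa)t$, (F5) yields
$$I((1+\kappa)t,s-\kappa)\le C\delta^{1/2}I(t,s).$$

Fix an integer $N>4n+2\lambda p$. Iterating, we get $I((1+\kappa)^Nt,s-N\kappa)\le C\delta^{N/2}$. For small $\delta$ this implies
$$w\le(1+\kappa)^{N+1}t\quad\text{on }B_{s-(N+1)\kappa}\cap\{d\ge\delta/2\}.$$
Indeed, $|\nabla\log w|\le C/d$, so a violating point would be the center of a ball of radius $c\kappa\delta$ on which $w>(1+\kappa)^Nt$. By (F3), that ball contributes at least $c\delta^{2n+\lambda p}$ to $I$.

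Apply this with $\delta,\delta/2,\delta/4,\dots$. We obtain
$$\sup_{B_1}w\le\big(1+C\delta^{1/(2p+2)}\big)\sup_{B_{3/2}\cap\{d\ge\delta\}}w .$$
Take $\delta=c\varepsilon^{2p+2}$. ∎

Lemma 2 and Harnack's inequality give
$$\sup_{|x|=r}w\le C\inf_{|x|=r}w.\tag{3.2}$$

### 3.2. Annuli and cutoffs

Let $L$ be a large constant, fixed below. Define

* in (P): $r_j=L^{-j}r_0$ and $\Omega_j=\Omega\cap\{|x|>r_j\}$;
* in (Q): $r_j=L^{j}r_0$ and $\Omega_j=\Omega\cap\{|x|<r_j\}$.

The sets $\Omega_j$ increase. Put
$$A_j=\Omega_j\setminus\Omega_{j-1},\qquad M_j=\sup_{\Omega_j}w,\qquad m_j=\inf_{\Omega_j}w .$$
By comparison, $M_j$ and $m_j$ are also the supremum and infimum of $w$ over $\{|x|=r_j\}$. Hence $M_j\le Cm_j$.

The *middle sphere* of $A_j$ has radius $\sqrt{r_{j-1}r_j}$. Take $L$ so large that uniform curves between points whose norms are within a factor 2 of this radius stay in $A_j$, at distance at least $cr_j$ from its two bounding spheres.

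From now on,
$$g=|\nabla u|+|\nabla v|,\qquad a=g^{p-2},\qquad \rho=\begin{cases}a&\text{if }p>n,\\ g^pd^2/v^2&\text{in the Lipschitz case.}\end{cases}$$
When $p<2$, every gradient that we multiply by $a$ vanishes a.e. on $\{g=0\}$, and the product is read as $0$ there.

**Lemma 3.** *For $L$ large there are cutoffs $0\le\eta_j\le1$, equal to $1$ on $\Omega_j$ and to $0$ outside $\Omega_{j+1}$, such that*
$$|\nabla\eta_j|\le C/r_j,\qquad a|\nabla\eta_j|^2\le Cr_j^{-2}\rho .$$

*Proof.* For $p>n$ take radial cutoffs.

In the Lipschitz case, $V(r)-v$ is a nonnegative supersolution in $\{|x|>r\}$, equal to $V(r)$ outside $\Omega$. The weak Harnack inequality on an annulus and (3.1) give $cV(r)\le V(2r)\le(1-c)V(r)$. Let $\widetilde V$ agree with $V$ at dyadic radii, with $\log\widetilde V$ piecewise linear in $\log r$.

By (F4), there is $\tau_0$ such that $|\nabla v|\ge cv/d$ where $d(x)\le\tau_0|x|$. By (3.1), there is $c_0$ such that $v>c_0\widetilde V(|x|)$ where $d(x)\ge\tau_0|x|$. Set
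$$\Phi(x)=\log\max\{v(x),\,c_0\widetilde V(|x|)\}.$$
Then $|\Phi-\log V(|x|)|\le C$. We claim that
$$|\nabla\Phi|\le C\,\frac{|\nabla v|\,d}{v\,|x|}.$$
Where $v>c_0\widetilde V$, the growth lemma forces $d\ge c|x|$, and $|\nabla\Phi|=|\nabla v|/v$. Elsewhere $|\nabla\Phi|\le C/|x|$ and $|\nabla v|d/v\ge c$. This proves the claim.

For $L$ large, $\inf_{|x|=r_{j+1}}\Phi\ge1+\sup_{|x|=r_j}\Phi$. On $A_{j+1}$ let $\eta_j$ be the truncation to $[0,1]$ of $1+\sup_{|x|=r_j}\Phi-\Phi$. ∎

### 3.3. A function that detects one band of values

In this subsection assume $M_J<1$ and $1\le j<J$. For $0<\varepsilon\le1/2$ define on $\Omega_J$
$$\Psi=\big(u-(1-\varepsilon)v\big)_+\Big(\frac{1-w}{\varepsilon}\Big)^{\theta},$$
where $\theta=\theta(p)>0$ is small. The constants in the next two lemmas are independent of $\varepsilon$ and of $1-M_J$.

**Lemma 4.** $\displaystyle\int a|\nabla(\Psi\eta_j)|^2\le Cr_j^{-2}\int_{A_{j+1}}\rho\Psi^2.$

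*Proof.* Put $\eta=\eta_j$, $G=u-(1-\varepsilon)v$, $H=v-u$ and $\sigma=(H/(G+H))^\theta$, so that $\Psi=G_+\sigma$. On $\{G>0\}$,
$$G|\nabla\sigma|\le\theta\big(\sigma|\nabla G|+\Psi|\nabla H|/H\big).$$
Write $\|f\|^2=\int_{\{G>0\}}a|f|^2$, and set
$$X=\|\eta\sigma\nabla G\|,\qquad Y=\|\eta\Psi\nabla H/H\|,\qquad Z=\|\Psi\nabla\eta\| .$$
These are finite, by $H\ge(1-M_J)v$, $g\in L^p(\Omega_J)$ and Lemma 3. For the same reasons, the test functions below lie in $W_0^{1,p}(\Omega_J)$.

Test the difference of the equations for $u$ and $(1-\varepsilon)v$ with $G_+\sigma^2\eta^2$. By (2.1),
$$X\le C\|G\nabla(\sigma\eta)\|\le C\theta(X+Y)+CZ .$$
Test the difference of the equations for $v$ and $u$ with $(\Psi\eta)^2/H$. This gives
$$Y\le C\|\nabla(\Psi\eta)\|\le C\big(X+\theta(X+Y)+Z\big).$$
For small $\theta$ the second inequality gives $Y\le C(X+Z)$, and the first then gives $X\le CZ$. Thus $\|\nabla(\Psi\eta)\|\le CZ$. Now apply Lemma 3. ∎

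**Lemma 5.** *There is $\beta>0$ such that for every measurable $E\subset A_j$,*
$$r_j^{-2}\int_E\rho\Psi^2\le C\big(|E|/r_j^n\big)^\beta\int a|\nabla(\Psi\eta_j)|^2 .$$

*Proof.* Normalize $r_j=V(r_j)=1$. Put $\phi=\Psi\eta_j$ and $\mathcal E=\int a|\nabla\phi|^2$. If $f$ vanishes on a fixed fraction of a ball of fixed radius containing $E$, the Hölder and Sobolev–Poincaré inequalities give
$$\int_Ef^2\le C|E|^{1/n}\int|\nabla f|^2.\tag{3.3}$$

Suppose $p>n$. Apply Lemma 1 with $s=p-2$ to $u$ and to $v$, with the compactly supported function $(\phi-\tau)_+$, and let $\tau\downarrow0$. Then
$$f=\big(|\nabla u|^{(p-2)/2}+|\nabla v|^{(p-2)/2}\big)\phi,$$
extended by zero, satisfies $\int|\nabla f|^2\le C\mathcal E$. It vanishes outside $\Omega_{j+1}$, so (3.3) proves the lemma.

Now consider the Lipschitz case. On $\{\phi>0\}$ we have $v/2\le u\le v$. Test the equations for $u$ and $v$ with $\phi^2/u$ and $\phi^2/v$, and add. This gives $\int g^p\phi^2/v^2\le C\int g^{p-1}\phi|\nabla\phi|/v$, and hence $\int g^p\phi^2/v^2\le C\mathcal E$. So for $0<\tau<1$,
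$$\int_{\{d<\tau\}}\rho\phi^2\le C\tau^2\mathcal E .$$

Let $\chi$ be a cutoff equal to $1$ on $A_j\cap\{d\ge\tau\}$ and supported within distance $\tau/2$ of that set. On the support of $\phi\chi$ we have $g\le C/\tau$ and $c\tau^\lambda\le v\le C$. Therefore $\int g^p|\nabla(\phi\chi)|^2\le C\tau^{-2}\mathcal E$. Apply Lemma 1 with $s=p$, and then (3.3) to $(|\nabla u|^{p/2}+|\nabla v|^{p/2})\phi\chi$. Altogether,
$$\int_E\rho\phi^2\le C\big(\tau^2+\tau^{-2\lambda-2}|E|^{1/n}\big)\mathcal E .$$
Optimize in $\tau$. ∎

### 3.4. Counting bands

**Proposition 6.** *For $0<\omega<1$ there are $\varepsilon_*\ge c\omega^C$ and an integer $J\le C\log(2/\omega)$ with the following property. If $r_0,r_J\le r_*$ and $m_0\le(1-\omega)M_0$, then $M_J\ge(1+\varepsilon_*)M_0$.*

*Proof.* We choose $\varepsilon_*$ and $J$ at the end. Suppose the conclusion fails. Multiply $u$ by a constant so that $(1+\varepsilon_*)M_0=1$. Then $M_J<1$, $M_0\ge1-\varepsilon_*$ and $m_0\le1-\omega$.

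Let $16\varepsilon_*\le\varepsilon\le\omega/2$. With the corresponding $\Psi$, put
$$W_j=V(r_j)^pr_j^{n-p},\qquad \mu_j=W_j^{-1}r_j^{-2}\int_{A_j}\rho\Psi^2\qquad(1\le j\le J).$$
By (3.1), $W_{j+1}\le CW_j$. By Caccioppoli's inequality, and Young's inequality when $p>n$,
$$r_j^{-2}\int_{A_j}\rho v^2\le CW_j.\tag{3.4}$$
In particular $\mu_j\le C$.

*Lower bound.* By comparison, on the middle sphere of $A_j$ we have $\sup w\ge M_0$ and $\inf w\le m_0$. Lemma 2 gives two points with $d\ge c\varepsilon^Cr_j$, one with $1-w\le\varepsilon/4$ and one with $1-w\ge\varepsilon$. A uniform curve joining them contains a point where
$$\varepsilon/4\le1-w\le\varepsilon/2,\qquad g/v\ge|\nabla w|\ge c\varepsilon/r_j .$$
By (F1) and (3.1), the bounds $\Psi\ge c\varepsilon v$ and $g\ge c\varepsilon v/r_j$ hold on a ball of radius $c\varepsilon^Cr_j$ about this point, and $v\geq c\varepsilon^CV(r_j)$ there. Thus, for a structural constant $\kappa\geq1$,
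$$\mu_j\ge c\varepsilon^\kappa.\tag{3.5}$$

*Recursion.* For $\varepsilon'<\varepsilon$ let
$$E_j=A_j\cap\{\varepsilon'<1-w<\varepsilon\},\qquad e_j=|E_j|/r_j^n .$$
On $A_j\setminus E_j$ we have $\Psi\le(\varepsilon')^\theta v$. Lemmas 4 and 5 and (3.4) give
$$\mu_j\le Ce_j^\beta\mu_{j+1}+C(\varepsilon')^{2\theta}.$$
Choose $\varepsilon'=c\varepsilon^{\kappa/(2\theta)}$ with $c$ small. By (3.5) the last term can be absorbed, so $\mu_j\le C_*e_j^\beta\mu_{j+1}$, with $C_*$ independent of $\varepsilon$. Multiply these inequalities and use the arithmetic–geometric mean inequality:
$$c\varepsilon^\kappa\le\big(C_*\bar e^{\,\beta}\big)^{J-1},\qquad\text{where }\ \bar e=\frac1{J-1}\sum_{j=1}^{J-1}e_j.\tag{3.6}$$

*Choice of band.* Put $\varepsilon_1=\omega/2$ and $\varepsilon_{i+1}=\varepsilon_i'$. The $N$ bands $\{\varepsilon_{i+1}<1-w<\varepsilon_i\}$, $1\le i\le N$, are disjoint. So one of them has $\bar e\le C/N$. Fix the structural constant $N$ so that $C_*(C/N)^\beta\le1/2$, and set $\varepsilon_*=\varepsilon_N/16\ge c\omega^C$. Then (3.6) gives $c\varepsilon_*^\kappa\le2^{1-J}$. This is false for a suitable $J\le C\log(2/\omega)$. ∎

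*Proof of Theorems A and B.* Suppose $\omega=1-m_0/M_0>0$. Then $m_j\le(1-\omega)M_j$ for all $j$, so Proposition 6 can be applied starting from the indices $0,J,2J,\dots$. As long as $r_{iJ}\le r_*$,
$$(1+c\omega^C)^iM_0\le M_{iJ}\le Cm_{iJ}\le CM_0 .$$
Hence $iJ\le C\omega^{-C}$.

In (Q) this says $\log(R/r_0)\le C\omega^{-C}$. Since $\log(M_0/m_0)\le C\omega$ by (3.2), we obtain the estimate in Theorem B.

In (P) every $i$ is allowed, which is a contradiction. So $w$ is constant on $\Omega\cap\{|x|>r_0\}$ for every small $r_0$. This proves uniqueness of the normalized kernel function.

Finally, take normalized Green functions with poles tending to $\xi$, or normalized kernel functions at points tending to $\xi$. By Harnack's inequality, (F3) and boundary Hölder continuity (from the growth lemma, or from Morrey's inequality when $p>n$), every subsequence has a further subsequence converging to a kernel function at $\xi$. This gives existence and, by uniqueness, convergence and continuity of $\xi\mapsto K_\xi$.

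If $K_\xi=K_{\xi'}$ with $\xi\ne\xi'$, this function vanishes on all of $\partial\Omega$, which is impossible. A continuous injection of the compact set $\partial\Omega$ is a homeomorphism onto its image. ∎

## 4. Proof of Theorem C

This section has its own notation. By taking products with Euclidean space, we may assume $n=2k+1$.

For $p$ near 1, the linearized conductivity $|\nabla v|^{p-2}$ is not integrable at a planar critical point. In a product domain the critical set then acts as a grounded conductor and absorbs perturbations. We use this to join two domains at every scale while keeping their solutions essentially independent.

Put
$$q=\frac{2k}{k+2},\qquad b=\frac2{q-p},\qquad b_p=\frac{p+\sqrt{p^2+12(p-1)}}{6(p-1)} .$$
Since $2/b_p=\sqrt{p^2+12(p-1)}-p$, the hypothesis gives
$$p<q<2,\qquad b<b_p,\qquad b(2-p)>2.$$

### 4.1. Planar preliminaries

The complex gradient of a nonconstant planar p-harmonic function is quasiregular. So its critical points are isolated and have nonzero index [BI, Ma]. The strong comparison principle holds in the plane [Ma, Theorem 2].

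The stream function of a p-harmonic $v$ is $p'$-harmonic, with gradient of length $|\nabla v|^{p-1}$. By [IM] it belongs to $C^{1,(p-1)b_p}_{\rm loc}$. Therefore
$$|\nabla v(y)|=O(|y-y_0|^{b_p})\quad\text{at each critical point }y_0.\tag{4.1}$$

**Lemma 7.** *There are $\varepsilon_0,C>0$ with the following property. Suppose $\operatorname{div}(\omega\mathcal A(\nabla v))=0$ in the unit disk, with $|\nabla\log\omega|\le\varepsilon_0$, $|\nabla v|\le1$ and $\nabla v(0)=0$. Then $|\nabla v(y)|\le C|y|^b$.*

*Proof.* If $\varepsilon_0$ is small, there is $r\in[\varepsilon_0,1/2]$ with $\sup_{B_r}|\nabla v|\le r^b$. Otherwise a $C^1_{\rm loc}$ limit of counterexamples would be p-harmonic, critical at $0$, and would satisfy $\sup_{B_r}|\nabla v|\ge r^b$ for all $r\le1/2$. This contradicts (4.1). Rescale and iterate. ∎

Consider the perforated strip
$$\Sigma=\{y\in\mathbb R^2:|y_2|<1\}\setminus\bigcup_{j\in\mathbb Z}\overline B\big((j,0),\tfrac14\big).$$

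**Lemma 8.** *Up to a constant factor, there is at most one positive p-harmonic function $v_*$ in $\Sigma$ that vanishes on $\partial\Sigma$ and is bounded on $\{y_1<0\}$. It satisfies $v_*(y+e_1)=\Lambda v_*(y)$ with $\Lambda>1$. Its critical set $Z$ is nonempty, periodic, finite in each period, and disjoint from $\partial\Sigma$.*

*Proof.* By the growth lemma, such a function tends to $0$ as $y_1\to-\infty$. By the Harnack and Carleson estimates and barriers, on $\{y_1=t\}$ it is comparable to its maximum there times $\operatorname{dist}(y,\partial\Sigma)$.

Given two such functions, let $M(t)$ and $m(t)$ be the supremum and infimum of their quotient on $\{y_1=t\}$. By comparison $M$ increases and $m$ decreases. Also $M\le Cm$. Translate by integers tending to $+\infty$ and normalize both functions by the same factor. A subsequence converges locally in $C^1(\overline\Sigma)$ to a pair whose quotient attains its maximum $M(\infty)$ and its minimum $m(\infty)$ in $\overline\Sigma$. Strong comparison, and Hopf's lemma at the boundary, where the gradients are nonzero, force this quotient to be constant. So $M(\infty)=m(\infty)$, which proves uniqueness.

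Uniqueness gives the translation rule and evenness in $y_2$. The maximum of $v_*$ on the axis between two consecutive holes is then a critical point. Hopf's lemma and the isolation of critical points give the rest. ∎

Fix $\frac13<t_0<t_1<\frac23$ such that the closure of $\Gamma=(t_0,t_1)\times(-1,1)$ misses $Z$.

### 4.2. One half of the domain

For small $\delta>0$ write $s+it=e^{i\pi/4+\delta(y_1+iy_2)}$. Let $S$ be the image of $\Sigma$, a thin perforated sector in $\{s,t>0\}$. Define
$$D=\{(x,t)\in\mathbb R^k\times\mathbb R:(|x|,t)\in S\},\qquad\Omega_+=D\times\mathbb R^k .$$
Points of $\Omega_+$ are written $(x,t,z)$. In this subsection all functions are radial in $x$. Thus they solve $\operatorname{div}(s^{k-1}\mathcal A(\nabla u))=0$ in the variables $(s,t,z)$, with $s=|x|$.

There is a positive solution $v$ in $D$ that vanishes continuously on $\partial D$. To obtain it, solve in $D\cap\{y_1<l\}$ with nonnegative data supported on $\{y_1=l\}$, normalize, and let $l\to\infty$. Let $\nu_j$ be the value of $v$ at $y=(j,\frac12)$. The Carleson estimate and the maximum principle give $v\le C\nu_j$ on $\{y_1\le j+1\}$, uniformly in $\delta$.

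To work in *level $j$ units*, divide lengths by $\ell_j=\delta e^{\delta j}$, functions by $\nu_j$, and the weight by its value at $y=(j,0)$. After a rigid motion, the planar coordinate is $\delta^{-1}(e^{\delta(y-j)}-1)$. As $\delta\to0$ it tends smoothly to $y-j$ on bounded sets, and the weight tends to $1$. We identify the two coordinates in limits.

By (F1) and Lemma 8, in these units $v\to v_*$ locally in $C^1(\overline\Sigma)$, uniformly in $j$. In particular $v_*$ exists. The unit of p-energy at level $j+1$ is $\Lambda^p+o(1)$ times the unit at level $j$.

Let $\chi\in C_c^\infty(-1,1)$ satisfy $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Put
$$\varphi=\delta^3\sum_{|j|\le J}\nu_j\,\chi(y_1-j)\,\chi(|z|/\ell_j).$$

**Proposition 9.** *For small $\delta$ there is $C_1\geq1$ such that, for every $J$, there is a p-harmonic function $u_J$ in $\Omega_+$ with boundary values $\varphi$ and*
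$$v\le u_J\le C_1\nu_j\quad\text{on }\{y_1\le j+1\},\ \text{ for all }j\in\mathbb Z .$$

*Proof.* Let $v+h_R$ be the solution in $\Omega_+\cap B_R$ with boundary values $v+\varphi$. For large $R$, comparison shows that $0\le h_R\le\max\varphi$ and that $h_R$ increases with $R$. Let $h$ be the limit, and set
$$u_J=v+h,\qquad\mathcal Q=(|\nabla v|+|\nabla h|)^{p-2}|\nabla h|^2 .$$
Since $p<2$,
$$|\mathcal A(\nabla v+\nabla h)-\mathcal A(\nabla v)|^{p'}\le C\mathcal Q,\qquad|\nabla h|^p\le C(\mathcal Q+|\nabla v|^p).\tag{4.2}$$
The same holds for $h_R$. Test with $(h_R-\varphi)\zeta^2$, where $\zeta=\zeta(y_1)$, and let $R\to\infty$. Young's inequality and Fatou's lemma give
$$\int\mathcal Q\zeta^2\le C\int|\nabla\varphi|^p\zeta^2+C\int|\nabla v|^{p-2}(h^2+\varphi^2)|\nabla\zeta|^2 .$$

Let $T_j$ be the integral of $\mathcal Q$ over $\{y_1<j+t_0\}$, in level $j$ units. The energy units grow geometrically. So taking $\zeta\equiv1$ gives $T_j\le C\delta^3$ for $j\ge J$. Taking $\zeta$ to vary between $j+t_0$ and $j+t_1$ gives, in level $j$ units and coordinates,
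$$T_j\le C\int_{\Gamma\times\mathbb R^k}h^2+C\delta^3.\tag{4.3}$$

**Claim.** *There is $N$ such that, for all small $\delta$ and all $j,J$, the bound $T_j\le\delta^2$ implies $T_{j-N}\le\delta^2$.*

Consider any sequence $\delta\to0$, with $j,J$ depending on $\delta$, along which $T_j\le\delta^2$. Relabel $j$ as $0$ and use level $0$ units. We will show that, along a subsequence,
$$\limsup\delta^{-2}T_{-N}\le C(1-c)^N,\tag{4.4}$$
with $C,c$ independent of $N$ and of the sequence. The Claim then follows by contradiction.

*Step 1: compactness.* Let $K=\Sigma\cap\{-l<y_1<0\}$ for a fixed $l$. By (4.2), the boundary values and (F1), $u_J$ is bounded in $C^{1,\alpha}(\overline K\times\mathbb R^k)$. Hence $|\nabla h|^2\le C\mathcal Q$ there. By Poincaré's inequality, $\tilde h=h/\delta$ is bounded in $H^1(K\times\mathbb R^k)$. By interpolation, $\nabla h\to0$ uniformly on this set.

Define
$$I_\delta(y)=\|\tilde h(y,\cdot)\|_{L^2(\mathbb R^k)} .$$
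Then $|\nabla I_\delta|\le\|\nabla_y\tilde h(y,\cdot)\|_{L^2}$. Along a subsequence, $I_\delta\to I$ weakly in $H^1(K)$ and strongly in $L^2(K)$, for every $l$. The limit vanishes on $\partial\Sigma$ and satisfies
$$\int_{\Sigma\cap\{y_1<0\}}|\nabla v_*|^{p-2}|\nabla I|^2\le C.\tag{4.5}$$

*Step 2: $I$ is a subsolution off $Z$.* Let $A=D\mathcal A(\nabla v_*)$, a $2\times2$ matrix, and let $\mathcal L=\operatorname{div}(A\nabla\,\cdot\,)$. For $y$ in a compact set avoiding $Z$, the function $\tilde h$ solves a linear divergence equation whose coefficients converge uniformly to $A\oplus|\nabla v_*|^{p-2}\mathrm{Id}$.

Test it with $\psi(y)\tilde h/(I_\delta+\kappa)$, where $\kappa>0$ and $\psi\ge0$ is smooth and supported in such a set. These test functions are bounded in $H^1$. Moreover,
$$\int\tilde h\nabla_y\tilde h\,dz=I_\delta\nabla I_\delta,\qquad\int A\nabla_y\tilde h\cdot\nabla_y\tilde h\,dz\ge A\nabla I_\delta\cdot\nabla I_\delta .$$
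It follows that
$$\int\frac{I_\delta}{I_\delta+\kappa}A\nabla I_\delta\cdot\nabla\psi\le o(1).$$
Letting $\delta\to0$ and then $\kappa\to0$ gives $\mathcal LI\ge0$ off $Z$.

*Step 3: $I$ vanishes on $Z$.* Fix $y_0\in Z$ with negative first coordinate. Its index is nonzero, so $v$ has critical points $y_\delta\to y_0$. Write $B_r=B(y_\delta,r)$. By Lemma 7, $|\nabla v|\le Cr^b$ on $B_r$ for $r\le2r_0$, where $r_0$ is small and fixed.

For $m\in\mathbb Z^k$ let $Q_m=m+[0,1]^k$, and define
$$e_m^2=\sum_{m'}2^{-|m-m'|}\int_{B_{2r_0}\times Q_{m'}}\mathcal Q,\qquad r_m=e_m^{2/(2+bp)},\qquad h_m=\operatorname*{avg}_{B_{r_m}\times Q_m}h .$$
We may assume $e_m>0$, since otherwise $h=0$ on $B_{2r_0}\times\mathbb R^k$. We have $\sum e_m^2\le C\delta^2$, and $e_m$ and $e_{m'}$ are comparable for adjacent $m,m'$.

For such a pair let $r=\max(r_m,r_{m'})$. By (4.2), the average of $|\nabla h|^p$ over $B_r\times(Q_m\cup Q_{m'})$ is at most $C(e_m^2r^{-2}+r^{bp})\le Cr_m^{bp}$. Poincaré's inequality on this convex set gives
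$$|h_m-h_{m'}|\le Cr_m^b=Ce_m^{2/q}.$$
Also $h_m\to0$ as $|m|\to\infty$, because $h$ is Lipschitz and square integrable. The Sobolev conjugate of $q$ in dimension $k$ is $2$. So the Sobolev inequality on $\mathbb Z^k$ gives
$$\sum_mh_m^2\le C\Big(\sum_me_m^2\Big)^{2/q}\le C\delta^{4/q}=o(\delta^2).\tag{4.6}$$

Next, interpolation with the $C^{1,\alpha}$ bound shows that $|\nabla h|$ is at most a constant times a positive power of $e_m$ on $B_{r_0}\times Q_m$. Put $\sigma=b(2-p)/2>1$. By the definition of $\mathcal Q$, for some $\gamma>0$,
$$\|\nabla h\|_{L^2(B_r\times Q_m)}\le C(r^\sigma+e_m^\gamma)e_m,\qquad r\le r_0 .$$
By the planar Poincaré inequality, the right side also bounds the difference between the averages of $h$ over $B_r\times Q_m$ and $B_{r'}\times Q_m$, for $r/2\le r'\le r$. Sum over dyadic radii from a fixed $r$ down to $r_m$, and apply Poincaré's inequality on $B_r\times Q_m$. This gives
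$$\Big(\operatorname*{avg}_{B_r\times Q_m}|h-h_m|^2\Big)^{1/2}\le C\Big(r^{\sigma-1}+e_m^\gamma\big(r^{-1}+|\log e_m|\big)\Big)e_m .$$
Square, sum over $m$, use (4.6), and let $\delta\to0$. We obtain
$$\operatorname*{avg}_{B(y_0,r)}I^2\le Cr^{2\sigma-2}.$$
Since $I\in H^1$, Fubini's theorem now gives circles shrinking to $y_0$ on which $\max I\to0$.

*Step 4: decay.* Let $t_*=(t_0+t_1)/2$. For $l\ge1$ let $M_l$ be the supremum of $I/v_*$ on $\{y_1=t_*-l\}$. The operator $\mathcal L$ is uniformly elliptic with smooth coefficients on $\overline\Gamma-e_1$. So (4.5), local boundedness and a boundary barrier give $M_1\le C$.

We first show that
$$I\le M_lv_*\quad\text{on }\{y_1<t_*-l\}.\tag{4.7}$$
Note that $\mathcal Lv_*=0$. In this region put $f=(I-M_lv_*-\kappa)_+$. Redefine $f$ as $0$ inside small circles about the points of $Z$, chosen so that $I<\kappa$ on them. Test with $f\zeta^2$, where $\zeta$ cuts off in $\Gamma-me_1$. Caccioppoli's and Poincaré's inequalities give
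$$\int\zeta^2A\nabla f\cdot\nabla f\le C\int_{\Gamma-me_1}|\nabla v_*|^{p-2}|\nabla I|^2 .$$
The right side tends to $0$ as $m\to\infty$, by (4.5). Hence $f=0$. Shrink the circles and let $\kappa\to0$ to get (4.7).

Off $Z$ we also have $\mathcal L|\nabla v_*|^{2-p}=0$; compare [Al]. To check this, write $\nabla v_*=ge$ with $e=(\cos\vartheta,\sin\vartheta)$. The relations $\operatorname{curl}(ge)=0$ and $\operatorname{div}(g^{p-1}e)=0$ say that
$$\big(\mathrm{Id}+(p-2)e\otimes e\big)\nabla\log g=\nabla^\perp\vartheta,$$
and the right side is divergence free.

Choose $y_0\in Z$ with first coordinate between $t_*-l-1$ and $t_*-l$. On a fixed small disk about $y_0$, compare $I$ with a multiple of $|\nabla v_*|^{2-p}$, using (4.7) on its boundary and the shrinking circles of Step 3. This gives $I\le M_lv_*/2$ on a smaller disk of fixed radius.

Now $M_lv_*-I$ is a nonnegative supersolution on the connected set $(\Sigma\cap\{y_1<t_*-l\})\setminus Z$. The weak Harnack inequality and Hopf's lemma give $M_lv_*-I\ge cM_lv_*$ on $\{y_1=t_*-l-1\}$. By periodicity, $c$ does not depend on $l$. Thus $M_{l+1}\le(1-c)M_l$.

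Finally, (4.3) and (4.7) give
$$\limsup\delta^{-2}T_{-N}\le C\Lambda^{2N}\int_{\Gamma-Ne_1}I^2\le CM_{N-1}^2 .$$
This proves (4.4), and with it the Claim.

For small $\delta$ we have $T_j\le\delta^2$ when $j\ge J$. By the Claim, the same holds for every $j$. The uniform bound in Step 1 then gives $u_J\le C\nu_j$ on $\{|y_1-j|\le1\}$. Since $\nu_j$ is increasing, the proposition follows. ∎

### 4.3. Joining two halves

Fix $\delta$ as in Proposition 9. Constants may now depend on $\delta$. Let
$$\iota(x,t,z)=(z,-t,x),\qquad\Omega_-=\iota\Omega_+ .$$
On $\Omega_+$, $t$ is comparable to $|x|$. On $\Omega_-$, $-t$ is comparable to $|z|$. So their closures meet only at $0$.

Let $\xi=(se_1,t,0)\in\partial\Omega_+$, where $s+it=e^{i(\pi/4-\delta)}$. Along the segment $[\xi,\iota\xi]$ the ratio $t/|x|$ strictly decreases. By this and symmetry, the segment meets $\overline{\Omega_+}\cup\overline{\Omega_-}$ only at its endpoints, and it does so transversally. Let $U$ be its open $\varrho$-neighborhood, with $\varrho$ small. Define
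$$U_j=e^{\delta j}U,\qquad\Omega=\Omega_+\cup\Omega_-\cup\bigcup_{j\in\mathbb Z}U_j .$$

*The domain $\Omega$ is NTA.* Suppose a domain is invariant under a dilation and is locally NTA away from $0$. Then it is NTA at all scales. Indeed, compactness and dilation give uniform constants in the balls $B(X,c|X|)$. Every larger boundary ball contains such a boundary ball of comparable size. Two points that lie in no common such ball can be joined by first moving each to a point with $d(X)\ge c|X|$, and then following the dilates of a fixed path.

This criterion applies to $D$, which is smooth away from $0$. So $\Omega_\pm$ are NTA. It then applies to $\Omega$, which near each nonzero boundary point is Lipschitz or coincides with $\Omega_\pm$.

*The solutions.* For $a\in\{1,\,2C_1^2\}$ let $\underline w$ equal $v$ in $\Omega_+$, $a\,v\circ\iota$ in $\Omega_-$, and $0$ elsewhere. This is a subsolution in $\mathbb R^n$. Let $w_J$ be the p-harmonic function with boundary values $\underline w$ in
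$$\Big(\Omega_+\cup\Omega_-\cup\bigcup_{|j|\le J}U_j\Big)\cap B(0,3e^{\delta J}).$$
Then $w_J\ge\underline w$, and $w_J$ increases with $J$.

Let $\tau\ge1$ be the least number such that $w_J\le\tau\delta^3\nu_j$ on $U_j$ for all $|j|\le J$. Since $\varphi\ge\delta^3\nu_j$ on $U_j\cap\partial\Omega_+$, comparison gives
$$w_J\le\tau u_J\ \text{ in }\Omega_+,\qquad w_J\le\tau a\,u_J\circ\iota\ \text{ in }\Omega_-.\tag{4.8}$$

Fix a small $\varrho_0$, independent of $\varrho$. Within distance $\varrho_0e^{\delta j}$ of the axis of $U_j$, the zero extension of $w_J$ is a subsolution bounded by $\tau aC_1\nu_j$. It vanishes on a fixed fraction of every ball centered on that axis with radius between $C\varrho e^{\delta j}$ and $\varrho_0e^{\delta j}$. The growth lemma gives
$$w_J\le C(\varrho/\varrho_0)^\alpha\,\tau aC_1\nu_j\quad\text{on }U_j .$$
Choose $\varrho$ so small that the right side is at most $\tau\delta^3\nu_j/2$ for both values of $a$. Minimality then forces $\tau=1$.

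Thus $w^a=\lim_Jw_J$ is positive and p-harmonic in $\Omega$, and locally bounded on $\overline\Omega$. By the growth lemma it vanishes continuously on $\partial\Omega$.

Choose $X_j\in\Omega_+$ with $y=(j,\frac12)$ and $z=0$. By (4.8) and Proposition 9,
$$\nu_j\le w^a(X_j)\le C_1\nu_j,\qquad a\nu_j\le w^a(\iota X_j)\le aC_1\nu_j .$$
For $a=2C_1^2$, the quotient $w^a/w^1$ is therefore at most $C_1$ at $X_j$ and at least $2C_1$ at $\iota X_j$. Both sequences tend to $0\in\partial\Omega$ as $j\to-\infty$. This proves Theorem C. ∎
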